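\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\title{Blow-up algebras and the Bondal--Orlov \\ localization conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy

\begin{abstract}
Bondal and Orlov conjectured that a resolution $f:Y \to X$ of a complex variety with rational singularities induces an equivalence
\[
D^b(Y)/\ker f_* \longrightarrow D^b(X). \]
By resolving the residue fields of $X$ over suitable blow-up algebras $B = R \oplus I_1 t \oplus I_2 t^2 \oplus \hdots$ we prove this, in every dimension, when $X$ is of log canonical type. This covers all klt singularities and all rational Gorenstein singularities.
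\end{abstract}

\maketitle

\section{Introduction}

In their 2002 ICM address \cite{BO}, A. Bondal and D. Orlov proposed to view the derived category of a variety with rational singularities as a quotient of that of a resolution. This is known when the fibers have dimension at most one \cite{BKS}. A. Efimov \cite{Efimov} proved it for certain blow-ups satisfying a vanishing condition, such as those of suitable cones over Fano varieties, see also \cite{KS}. Quotient singularities were studied by N. Pavic and E. Shinder \cite{PS}, and a homological version of the conjecture was proved by M. Mauri and E. Shinder \cite{MS}.

Let $f:Y \to X$ be a proper morphism of complex varieties. We write $D^b$ for the bounded derived category of coherent sheaves, and $f_*,f^*$ for the derived functors. We call $f$ a {\em localization} if the induced functor
\[
D^b(Y)/\ker f_* \longrightarrow D^b(X) \]
is an equivalence. The conjecture says that every resolution with $f_* \OO_Y = \OO_X$ is a localization. For such a resolution $f_*f^*G = G$, but $f^*G$ is usually unbounded, and truncating it changes its direct image.

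Our first result reduces the problem to residue fields. For a point $x \in X$, closed or not, let $(R,\mm,\kappa)$ be its local ring and put $Y_x = Y \times_X \Spec R$. A complex on $Y_x$ is {\em torsion} if its cohomology is supported on the closed fiber. We say that $f$ {\em lifts} $x$ if, for every $M \in D^b(Y_x)$, every morphism $\kappa \to f_*M$ factors as
\[
\kappa \xrightarrow{\ \simeq\ } f_*N \xrightarrow{\ f_*\beta\ } f_*M \]
for some torsion complex $N \in D^b(Y_x)$ and some $\beta : N \to M$.

\begin{theorem}
If $f$ lifts every point of $X$, then $f$ is a localization.
\end{theorem}

To lift a point we pass to a blow-up algebra, a tool also used by K. De Laet and L. Le Bruyn \cite{DLB}. They studied the singular point of a Sklyanin algebra by passing to its blow-up algebra and reading off the local structure from the weights of the new $\C^*$-action. Here we resolve $\kappa$ over a blow-up algebra, and we truncate $f^*\kappa$ by weight instead of by cohomological degree. This truncation preserves the direct image.

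\begin{theorem}
Let $\OO_{Y_x} = \II_0 \supset \II_1 \supset \hdots$ be coherent ideals with $\II_a \II_b \subset \II_{a+b}$, and put $I_a = H^0(Y_x,\II_a)$. Assume that
\begin{enumerate}
\item $I_0=R$, $I_1 = \mm$, and the blow-up algebra $B = R \oplus I_1 t \oplus I_2 t^2 \oplus \hdots$ is finitely generated over $R$,
\item $H^q(Y_x,\II_a)=0$ for all $q>0$ and $a \geq 0$,
\item for every $e$ we have $\II_a \subset \mm^e \OO_{Y_x}$ when $a$ is large.
\end{enumerate}
Then $f$ lifts $x$.
\end{theorem}

The closest earlier statement is the criterion of \cite{Efimov}, which requires the same vanishing for the powers of the exceptional ideal of a blow-up. In Theorem~2, $Y$ need not be the blow-up defined by $B$, and the filtration may change with the point. This lets us take $B$ from the minimal model program.

A normal variety $U$ is {\em of log canonical type} if $(U,\Delta)$ is log canonical for some effective $\Q$-divisor $\Delta$. Our main result is

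\begin{theorem}
Let $f:Y \to X$ be a proper birational morphism of complex varieties with rational singularities, for instance a resolution of $X$. Assume that every point of $X$ has a neighborhood of log canonical type or a fiber of dimension at most two. Then $f$ is a localization.
\end{theorem}

Klt singularities are rational, and rational Gorenstein singularities are canonical \cite[5.22, 5.24]{KM}. So the conjecture holds for both classes in every dimension. We know of no earlier proof of this, even for hypersurface singularities. The clause on two-dimensional fibers, which covers all threefolds, is included because its proof is short. It may have been obtained elsewhere and we claim no priority for it. We do not settle the conjecture for rational singularities that satisfy neither hypothesis. These can occur only in dimension at least four.

\section{Residue fields and localizations}

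A morphism $\alpha : f_*M \to G$ in $D^b(X)$, with $M \in D^b(Y)$, is {\em realizable} if $\alpha = \iota \circ f_*\beta$ for some $\beta : M \to N$ in $D^b(Y)$ and some isomorphism $\iota : f_*N \to G$. Completing $\beta$ to a triangle, this is equivalent to the existence of $\gamma : L \to M$ in $D^b(Y)$ such that
\[
f_*L \xrightarrow{\ f_*\gamma\ } f_*M \xrightarrow{\ \alpha\ } G \]
extends to a distinguished triangle. We call $G$ {\em reachable} if all morphisms $f_*M \to G$ are realizable, for all $M$.

\begin{lemma}
Let $G_2 \to G \to G_1 \to$ be a distinguished triangle with $G_2$ reachable. A morphism $\alpha : f_*M \to G$ is realizable if the composition $f_*M \to G_1$ is. In particular, the reachable objects form a triangulated subcategory of $D^b(X)$.
\end{lemma}

\begin{proof}
Choose $\gamma_1 : L_1 \to M$ for the composition, and complete $\alpha$ to a triangle $F \to f_*M \to G \to$. The octahedral axiom gives a triangle
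\[
F \longrightarrow f_*L_1 \xrightarrow{\ \delta\ } G_2 \longrightarrow \]
such that $F \to f_*L_1 \to f_*M$ is the given map. As $\delta$ is realizable, there is $\gamma_2 : L \to L_1$ with $f_*L \simeq F$ over $f_*L_1$. Then $\gamma = \gamma_1 \gamma_2$ shows that $\alpha$ is realizable. Reachable objects are therefore closed under extensions, and they are clearly closed under shifts.
\end{proof}

\noindent
{\bf Proof of Theorem 1 :} We first show that every object of $D^b(X)$ is reachable. A coherent sheaf has a finite filtration whose factors are ideal sheaves on integral closed subschemes of its support. By Lemma~1 and noetherian induction it is thus enough to treat $\OO_V$ for an integral closed subscheme $V$, assuming that all complexes supported on a proper closed subset of $V$ are reachable.

Let $x$ be the generic point of $V$ and let $\alpha : f_*M \to \OO_V$ be given. Grothendieck duality over $R=\OO_{X,x}$ commutes with $f_*$, preserves torsion complexes, and fixes $\kappa$ up to shift. So the dual of the lifting property provides a torsion complex $N_x \in D^b(Y_x)$, a morphism $\beta_x : M_x \to N_x$ and an isomorphism $\iota : f_*N_x \to \kappa$ with $\alpha_x = \iota \circ f_*\beta_x$.

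Let $i : \Spec R \to X$ and $j : Y_x \to Y$ be the natural maps, which are flat and affine. Adjunction turns $\beta_x$ and $\iota^{-1}$ into morphisms
\[
\beta : M \to j_*N_x, \qquad \epsilon : \OO_V \to i_*\kappa \simeq f_*j_*N_x \qquad \text{with} \qquad \epsilon \alpha = f_*\beta. \]
Represent $N_x$ by a bounded complex of coherent sheaves killed by a power of $\mm$. Then $j_*N_x$ is the filtered union of its coherent subcomplexes $N$ with $j^*N = N_x$. These are uniformly bounded and supported over $V$. Hence
\[
\Hom(C,j_*N_x) = \varinjlim~\Hom(C,N) \]
for every bounded above complex $C$ with coherent cohomology. Apply this to $M$, $f^*\OO_V$ and $f^*f_*M$. For large $N$ we obtain
\[
\beta' : M \to N, \qquad \epsilon' : \OO_V \to f_*N \qquad \text{with} \qquad \epsilon' \alpha = f_*\beta', \]
lifting $\beta$ and $\epsilon$. The morphism $\epsilon'$ is an isomorphism at $x$ between complexes supported on $V$, so its cone is reachable. As $\epsilon'\alpha$ is realizable, so is $\alpha$ by Lemma~1.

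Now let $\Phi : D^b(Y)/\ker f_* \to D^b(X)$ be the induced functor. Realizing $0 \to G$ shows that $\Phi$ is essentially surjective. Given $\alpha : f_*M_1 \to f_*M_2$, realize
\[
(\alpha,1) : f_*(M_1 \oplus M_2) \longrightarrow f_*M_2 \]
by $(\beta_1,\beta_2) : M_1 \oplus M_2 \to N$. Then $f_*\beta_2$ is an isomorphism and $\alpha = \Phi(\beta_2^{-1}\beta_1)$. So $\Phi$ is full.

Finally, let $\Phi(\phi)=0$ and let $\psi$ be the morphism following $\phi$ in a triangle. Then $\Phi(\psi)$ is split injective, and by fullness $\Phi(\rho \psi)=1$ for some $\rho$. Since $\Phi$ kills no nonzero object, $\rho\psi$ is invertible. Thus $\psi\phi=0$ gives $\phi=0$, and $\Phi$ is faithful. $\hfill \qed$

\vskip 3mm

When lifting a point we may replace $Y_x$ by a higher model, and this model may depend on the point.

\begin{lemma}
Let $g : W \to Y_x$ be proper with $g_*\OO_W = \OO_{Y_x}$. If $fg$ lifts $x$, then so does $f$.
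\end{lemma}

\begin{proof}
For $M \in D^b(Y_x)$ put $M' = \tau_{\geq -n}\, g^*M$. The projection formula gives a triangle
\[
g_* \tau_{<-n}\, g^*M \longrightarrow M \longrightarrow g_*M' \longrightarrow \]
As $g_*$ has finite cohomological dimension, the first map vanishes for large $n$. So $M \to g_*M'$ has a retraction. Given $\kappa \to f_*M$, lift its composition with $f_*M \to f_*g_*M'$ by a morphism $N' \to M'$ on $W$. Then $N=g_*N' \to g_*M' \to M$ lifts the given morphism.
\end{proof}

\section{Truncating the derived fiber}

Fix a point $x \in X$. By a {\em model} of $\kappa$ we mean a morphism $f^*\kappa \to N$, with $N \in D^b(Y_x)$ torsion, whose adjoint $\kappa \to f_*N$ is an isomorphism. By adjunction, $f$ lifts $x$ if and only if every morphism from $f^*\kappa$ to an object of $D^b(Y_x)$ factors through a model.

We will represent the derived fiber $f^*\kappa$ by the complex $P$ obtained by tensoring a free resolution of $\kappa$ with $\OO_{Y_x}$. Our models will be quotient complexes of $P$ whose terms have no higher cohomology, so that $f_*$ is computed by global sections.

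\subsection{From $B$ to $D^b(Y_x)$} In the situation of Theorem~2, put $I_a=R$ and $\II_a = \OO_{Y_x}$ for $a<0$. Write $u=t^{-1}$ and consider
\[
\widetilde{B} = B[u] = \bigoplus_{a \in \Z} I_a t^a \subset R[t,t^{-1}], \qquad \mathcal{B} = \bigoplus_{a \in \Z} \II_a t^a. \]
The graded ring $\widetilde{B}$ is noetherian, and $\mm \oplus \bigoplus_{a \neq 0} I_at^a$ is its unique maximal homogeneous ideal. So its finitely generated graded modules have minimal graded free resolutions \cite[\S 1.5]{BH}. The quotient $\widetilde{B}/(u) = \bigoplus_{a \geq 0} I_a/I_{a+1}$ is a connected graded $\kappa$-algebra, and the image of $\widetilde{B}$ in $\kappa[t,t^{-1}]$ is $\kappa[u]$.

\vskip 3mm
\noindent
{\bf Proof of Theorem 2 :} Let $F$ be the minimal graded free resolution of $\kappa[u]$ over $\widetilde{B}$, with terms the finite sums
\[
F^{-j} = \bigoplus_l \widetilde{B}(-a_{jl}). \]
As $u$ is a nonzerodivisor on $\widetilde{B}$ and on $\kappa[u]$, the complex $F/uF$ is the minimal resolution of $\kappa$ over $\widetilde{B}/(u)$. This algebra is connected, whence
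\[
a_{jl} \geq j. \]
Let $F_w$ be the part of $F$ of weight $w$. It has terms $\bigoplus_l I_{w-a_{jl}}$ and resolves the weight $w$ part of $\kappa[u]$. So $F_0$ is a free resolution of $\kappa$ over $R$, and $F_w$ is exact for $w \geq 1$.

Let $P_w$ be the weight $w$ part of $F \otimes_{\widetilde{B}} \mathcal{B}$, with terms $\bigoplus_l \II_{w-a_{jl}}$. Then $P=P_0 = F_0 \otimes_R \OO_{Y_x}$ represents $f^*\kappa$. For $w \geq 1$, multiplication by $u^w$ identifies $P_w$ with a subcomplex of $P$, and we put
\[
N_w = P/P_w, \qquad N_w^{-j} = \bigoplus_l \OO_{Y_x}/\II_{w-a_{jl}}. \]
These terms vanish for $j \geq w$, and they are torsion because $\mm^a \OO_{Y_x} \subset \II_a$. By assumption (2) they have no higher cohomology, and $H^0(Y_x,\OO_{Y_x}/\II_a) = R/I_a$. Therefore
\[
f_*N_w = F_0/u^wF_w, \]
and the adjoint of $P \to N_w$ is the quotient map $F_0 \to F_0/u^wF_w$. As $F_w$ is exact, this is a quasi-isomorphism. So every $P \to N_w$ is a model.

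Now take $\psi : P \to M$ with $M \in D^b(Y_x)$. Let $J$ be a bounded below resolution of $M$ by injective quasi-coherent sheaves, and let $J' \subset J$ consist of the sections supported on the closed fiber. This is a complex of injectives computing local cohomology. As $P$ is acyclic off the closed fiber, $\psi$ is represented by a chain map $P \to J'$.

Since $P$ is bounded above and $J'$ is bounded below, this chain map has finitely many nonzero components. Each has coherent torsion image, so vanishes on $\mm^e P^{-j}$ for some $e$. By assumption (3) the chain map vanishes on $P_w$ for large $w$. Hence $\psi$ factors through $N_w$. $\hfill \qed$

\begin{remark}
Neither smoothness of $Y$ nor ampleness of $\II_a$ was used. The theorem therefore applies to a filtration pulled back from a partial resolution, provided its cohomology is unchanged.
\end{remark}

\subsection{Fibers of dimension at most two} For small fibers no filtration is needed. The argument below is in the spirit of Bridgeland's tilting construction for one-dimensional fibers \cite{Bridgeland}.

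\begin{proposition}
If $f_*\OO_{Y_x} = R$ and $\dim f^{-1}(x) \leq 2$, then $f$ lifts $x$.
\end{proposition}

\begin{proof}
By the theorem on formal functions, $H^q$ vanishes on coherent sheaves on $Y_x$ for $q \geq 3$. As $H^2(\OO_{Y_x})=0$, it follows that $H^2$ vanishes on globally generated coherent sheaves.

Let $F$ be a resolution of $\kappa$ by finitely generated free $R$-modules and put $P = F \otimes_R \OO_{Y_x}$. For $n \geq 2$ set
\[
\mathcal{C} = \operatorname{coker}(P^{-n-1} \to P^{-n}), \qquad \mathcal{H} = \ker(\mathcal{C} \to P^{-n+1}). \]
The image of $P^{-n-1}$ is globally generated, so $H^1(\mathcal{C})=0$. Choose $\mathcal{T} \subset \mathcal{H}$ maximal among the coherent subsheaves with $H^2(\mathcal{T})=0$. Then $H^0(\mathcal{H}/\mathcal{T})=0$, for otherwise we could enlarge $\mathcal{T}$ by the preimage of the sheaf generated by a section.

The sheaf $\mathcal{C}/\mathcal{T}$ is globally generated, and its $H^1$ lies between $H^1(\mathcal{C})=0$ and $H^2(\mathcal{T})=0$. So it has no higher cohomology. Its sections inject into $F^{-n+1}$, and their image contains the boundaries and consists of cycles. As $F$ is exact at this place, the quotient complex
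\[
N = (\, \mathcal{C}/\mathcal{T} \to P^{-n+1} \to \hdots \to P^0 \,) \]
has $\kappa \simeq f_*N$. Its cohomology sheaves are quotients of those of $P$, so $P \to N$ is a model. The kernel of $P \to N$ lives in degrees $\leq -n$. Hence any given morphism from $P$ to a bounded complex factors through $N$ when $n$ is large.
\end{proof}

\subsection{The log canonical blow-up} It remains to find the filtration of Theorem~2. We follow the terminology of \cite{KM} and abbreviate log canonical to lc. We use three known results, stated for $\Q$-divisors and quasi-projective varieties.

\begin{itemize}
\item[(A)] (\cite[1.34, 1.38]{Kollar}) Let $(X,\Delta)$ be lc and let $E$ be a divisor over $X$ of discrepancy $-1$. There is a projective crepant birational morphism from a $\Q$-factorial dlt pair to $(X,\Delta)$ on which $E$ is a divisor.

\item[(B)] (\cite[Theorem 1.1]{Birkar}, see also \cite{HX}) Let $Z \to X$ be projective and birational, and let $(Z,\Gamma)$ be $\Q$-factorial dlt. Suppose that $S \geq 0$, that $(Z,\Gamma+S)$ is lc, and that $K_Z+\Gamma+S \sim_{\Q,X} 0$. Then a $(K_Z+\Gamma)$-minimal model program over $X$ with scaling of an ample divisor terminates, and on its end product $K+\Gamma$ is semi-ample over $X$.

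\item[(C)] (\cite{Ambro}, \cite[Theorem 6.3(i)]{Fujino}) Let $W$ be smooth, $\Xi$ a boundary with simple normal crossing support, and $p : W \to T$ projective. Let $L$ be a Cartier divisor with $L-K_W-\Xi$ semi-ample over $T$. Then every associated point of $R^qp_*\OO_W(L)$ is the image of the generic point of $W$ or of an lc center of $(W,\Xi)$.
\end{itemize}

The next construction is a log canonical variant of the plt blow-ups of Shokurov and Prokhorov, see \cite{Xu}.

\begin{proposition}
Let $X$ be of log canonical type and let $x$ be a non-generic point with closure $V$. After replacing $X$ by an affine neighborhood of $x$, there are a projective birational morphism $\pi : Z \to X$, a $\Q$-factorial dlt pair $(Z,\Gamma)$ and a prime divisor $S \subset Z$ such that
\begin{enumerate}
\item $(Z,\Gamma+S)$ is lc and $K_Z+\Gamma+S \sim_{\Q,X} 0$,
\item $-S$ is semi-ample over $X$,
\item $S = \pi^{-1}(V)$ as sets.
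\end{enumerate}
\end{proposition}

\begin{proof}
Let $(X,\Delta)$ be lc with $X$ affine. Take a log resolution of this pair and of the ideal $\II_V$. Shrink $X$ so that every component $E$ of the preimage of $V$ dominates $V$. Let $c \geq 0$ be the minimum over these components of the log discrepancy of $E$ divided by $\operatorname{ord}_E \II_V$. Choose $m>c$ general divisors $D_1,\hdots,D_m$ cut out by elements of $\II_V$, and replace $\Delta$ by $\Delta + \frac{c}{m} \sum D_i$. The pair is still lc, and a component $E$ attaining the minimum now has discrepancy $-1$.

By (A) there is a crepant $\Q$-factorial dlt model $(Z_0,\Gamma_0+E)$. The pair $(Z_0,\Gamma_0)$ is dlt and $K_{Z_0}+\Gamma_0 \sim_{\Q,X} -E$. Run the program in (B). The transform of $E$ is positive on each contracted ray, so it is never contracted. Each step is trivial for $K+\Gamma_0+E$, so the corresponding pair stays lc. The end product $(Z,\Gamma)$ and the transform $S$ of $E$ thus satisfy (1) and (2).

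As $-S$ is nef over $X$, a fiber meeting $S$ is contained in $S$ \cite[3.39]{KM}. Since $\pi(S)=V$, this gives (3).
\end{proof}

\begin{lemma}
If moreover $X$ has rational singularities, then $R^q\pi_*\OO_Z(-aS)=0$ for all $q>0$ and $a \geq 0$.
\end{lemma}

\begin{proof}
The variety $Z$ is $\Q$-factorial and dlt, so it is klt and has rational singularities. This settles $a=0$. It also shows that for every $a$ the sheaves in question are supported on $V$. Let $a \geq 1$ and $D=-aS$.

Because $(Z,\Gamma+S)$ is lc, $S$ contains no lc center of $(Z,\Gamma)$. So the generic points of these centers lie in the open set $U \subset Z-S$ on which $(Z,\Gamma)$ has simple normal crossings. By \cite{Szabo} there is a projective log resolution $h : W \to Z$ of $(Z,\Gamma+S)$ which is an isomorphism over $U$. Write
\[
h^*(K_Z+\Gamma) = K_W + \Theta_1 + \Theta_2, \]
where $\Theta_1$ collects the components of coefficient $1$ and $\Theta_2$ those of smaller coefficient. All strata of $\Theta_1$ meet $h^{-1}(U)$. Put
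\[
L = \lceil h^*D - \Theta_2 \rceil, \qquad \Xi = \Theta_1 + \{ \Theta_2 - h^*D \}. \]
No component of $\Theta_1$ occurs in $h^*D$, so $\Xi$ is a boundary whose lc centers are the strata of $\Theta_1$. Moreover
\[
L - K_W - \Xi = h^*(D-K_Z-\Gamma) \sim_{\Q,X} (a-1)\, h^*(-S) \]
is semi-ample over $X$ and trivial over $Z$.

The divisor $L - \lfloor h^*D \rfloor$ is effective and exceptional, so $R^0h_*\OO_W(L) = \OO_Z(D)$. For $q>0$ the sheaf $R^qh_*\OO_W(L)$ vanishes on $U$, while by (C) its associated points lie in $U$. So it is zero, and
\[
R^q\pi_*\OO_Z(D) = R^q(\pi h)_*\OO_W(L). \]
By (C) again, the associated points of this sheaf lie in $\pi(U)$, which is disjoint from $V$. For $q>0$ the sheaf is supported on $V$, so it vanishes.
\end{proof}

The following standard covering argument transfers this vanishing to a resolution.

\begin{lemma}
Let $h : W \to Z$ be a resolution such that $h^*S$ has simple normal crossing support. Then $h_*\OO_W(-\lceil a\, h^*S \rceil) = \OO_Z(-aS)$ in $D^b(Z)$ for all $a$.
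\end{lemma}

\begin{proof}
Working locally on $Z$, let $r$ be minimal with $rS$ principal, and consider the cyclic covers
\[
Z' = \Spec_Z \bigoplus_{a=0}^{r-1} \OO_Z(-aS), \qquad W' = \Spec_W \bigoplus_{a=0}^{r-1} \OO_W(-\lceil a\, h^*S \rceil). \]
The first is normal and \'etale in codimension one over the klt variety $Z$, so it has rational singularities \cite[5.20, 5.22]{KM}. The second is the normalization of $W$ in the function field of $Z'$. It is branched only along a normal crossing divisor, so it has quotient singularities, which are rational.

Hence the derived direct image of $\OO_{W'}$ on $Z'$ is $\OO_{Z'}$. Taking eigensheaves proves the claim for $0 \leq a < r$, and the projection formula gives the remaining cases.
\end{proof}

\noindent
{\bf Proof of Theorem 3 :} Both varieties have rational singularities, so $f_*\OO_Y=\OO_X$. By Theorem~1 it suffices to lift every point $x$. Proposition~1 does this when the fiber has dimension at most two, in particular at the generic point.

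For any other point, shrink $X$ and take $\pi : Z \to X$ and $S$ from Proposition~2. Choose a smooth variety $W$ with proper birational morphisms $g : W \to Y$ and $h : W \to Z$ over $X$, such that $h^*S$ has simple normal crossing support. As $g_*\OO_W = \OO_Y$, Lemma~2 reduces us to showing that $\pi h$ lifts $x$. We apply Theorem~2 to the restrictions to $W_x$ of the ideals
\[
\II_a = \OO_W(-\lceil a\, h^*S \rceil), \]
which satisfy $\II_a\II_b \subset \II_{a+b}$.

Lemmas 3 and 4 give assumption (2), and identify $I_a$ with the localization at $x$ of $H^0(Z,\OO_Z(-aS))$. In particular $I_0=R$, and $I_1=\mm$ because $\pi(S)=V$.

Choose $r>0$ such that $-rS$ is Cartier and globally generated. The algebra $\bigoplus_m H^0(Z,\OO_Z(-mrS))$ is then finitely generated, and each $\bigoplus_m H^0(Z,\OO_Z(-(mr+i)S))$ with $0 \leq i<r$ is a finite module over it. So $B$ is finitely generated, which completes (1).

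Finally, $\II_{mr} = \II_r^m$, and the zero set of $\II_r$ is the whole preimage of $V$. This gives (3). $\hfill \qed$

\vskip 3mm

Combining Theorem~3 with the homotopy finiteness theorem of \cite{Efimov}, we also control the kernel.

\begin{corollary}
In the situation of Theorem~3, the sequence
\[
K_0(\ker f_*) \longrightarrow G_0(Y) \longrightarrow G_0(X) \longrightarrow 0 \]
is exact, and $\ker f_*$ is generated by a single object as a thick subcategory. In particular, if $Y$ is smooth and proper, then $f_*$ is a smooth categorical compactification of $D^b(X)$ in the sense of \cite{Efimov}.
\end{corollary}

\begin{proof}
The sequence is the one attached to any Verdier quotient. For the second claim, write $\ker f_*$ as the filtered union of its thick subcategories $\mathcal{K}_i$ generated by one object. By Theorem~3, $D^b(X)$ is the colimit of the dg quotients $D^b(Y)/\mathcal{K}_i$.

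By \cite{Efimov}, $D^b(X)$ and $D^b(Y)$ are compact among dg categories up to Morita equivalence. Compactness of the first gives a Morita section $s : D^b(X) \to D^b(Y)/\mathcal{K}_i$ for some $i$. By compactness of the second, $s f_*$ agrees with the quotient functor after enlarging $i$. That quotient functor then kills $\ker f_*$, so $\ker f_* = \mathcal{K}_i$.
\end{proof}

\end{document}
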